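\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{assumption}[subsection]{Assumption}
\newcommand{\Irr}{\mathrm{Irr}}\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\OO}{\mathrm O}
\newcommand{\bG}{\mathbf G}\newcommand{\bR}{\mathbf R}\newcommand{\bJ}{\mathbf J}
\newcommand{\g}{\mathfrak g}\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
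\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\la}{\lambda}\newcommand{\eps}{\varepsilon}\newcommand{\w}{\widetilde}

\title{Inductive Dade Condition in defining Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For a finite reductive group and its defining prime, assumed good, we compute the alternating sum in Dade's conjecture by a recursion over nilpotent orbits. We deduce the Character Triple Conjecture for the special linear and unitary groups, and in good characteristic for the symplectic groups, $\mathsf G_2(q)$ and $\mathsf F_4(q)$. For these groups this extends Sp\"ath's theorem on the inductive McKay condition to characters of every defect. We also prove Dade's ordinary conjecture for all simple classical groups in odd defining characteristic.
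\end{abstract}
\maketitle

\section{Introduction}
The McKay conjecture gives a local count of the irreducible characters of degree prime to $p$. Dade's conjecture \cite{Da} does so for characters of any defect. Let $G$ be a finite group with $\OO_p(G)=1$, let $B$ be a $p$-block and $d>0$. Let $\cC^d(B)_\pm$ be the set of pairs $(\sigma,\theta)$, where $\sigma=(1=Q_0<\dots<Q_j)$ is a chain of $p$-subgroups with $Q_i\lhd Q_j$ and $(-1)^j=\pm1$, and $\theta\in\Irr(G_\sigma)$ has defect $d$ and lies in a block inducing to $B$. Dade's ordinary conjecture is the equation
\[|\cC^d(B)_+/G|=|\cC^d(B)_-/G|.\]
Sp\"ath's \emph{Character Triple Conjecture} \cite[Conjecture 6.3]{Sp17} requires more. Whenever $G\lhd A$, there should be an $A_B$-equivariant bijection between these sets under which the character triples $(A_{\sigma,\theta},G_\sigma,\theta)$ are $G$-block isomorphic. For the covering groups of a simple group this is the \emph{inductive Dade condition}, to which \cite{Sp17} reduces Dade's projective conjecture. The case of maximal defect of the Character Triple Conjecture implies the inductive Alperin--McKay condition \cite[Theorem 4.1]{Ro}, and so the inductive McKay condition.

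For groups of Lie type in characteristic $p$, the inductive McKay condition is the main theorem of \cite{Sp12}, and is one step in the proof of the McKay conjecture \cite{CS26}. That theorem has been refined to include blocks \cite{Sp13} and Galois automorphisms \cite{Ru,Jo}. These results all concern characters of degree prime to $p$. For the other defects, Dade's equation is known for linear and unitary groups \cite{OU,Su,Ku,Bi} and for several series of small rank, see for instance \cite{HH}. To our knowledge it was open for symplectic and orthogonal groups of arbitrary rank, and the inductive condition was open for every series of unbounded rank.

\begin{theorem}\label{main}
Let $q$ be a power of $p$, and let $G$ be a quasi-simple quotient of one of
\[\SL_n(q),\quad \mathrm{SU}_n(q),\quad \Sp_{2n}(q)\ (p\ge3),\quad \mathsf G_2(q)\ (p\ge5),\quad \mathsf F_4(q)\ (p\ge5).\]
Then the Character Triple Conjecture holds for $G$ and $p$. In particular $G/\mathrm Z(G)$ satisfies the inductive Dade condition for $p$ if its Schur multiplier is not exceptional.
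\end{theorem}

\begin{theorem}\label{main2}
Let $q$ be a power of an odd prime $p$. Dade's ordinary conjecture holds for the $p$-blocks of $\Omega^\eps_n(q)$, $n\ge5$, and of every finite simple classical group of characteristic $p$.
\end{theorem}

The difficulty is that the characters of parabolic subgroups are not known. Theorem \ref{rec} avoids them. It is a recursion, valid for all Lie types in good characteristic, that determines the alternating sum from characters of reductive subgroups. Its proof moves a real cocharacter and integrates with respect to the Euler characteristic. We then solve the recursion using Lusztig's classification.

The cancellation of Olsson and Uno \cite{OU} for $\GL_n(q)$ is a precursor of Theorem \ref{rec}. The characters $\zeta_e$ below are Kawanaka's \cite{Ka}, and the exchange of root subgroups along a path of cocharacters is adapted from the theory of Whittaker models \cite{GGS}. In type $\mathsf A$ we use the criterion of \cite{Sp12} and coordinates like those of \cite{Ma}.

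We do not obtain the inductive condition for all groups of Lie type. In particular we do not settle bad primes, the types $\mathsf E_n$, or the spin blocks and the action of automorphisms for orthogonal groups.

\section{Criterion for the inductive Dade condition}
We first encode the conjecture in polynomials, and then prove the recursion for them.

\begin{notation}
Put $k=\mathbb F_q$. Subscripts denote stabilisers. For $\theta\in\Irr(H)$ define $d(\theta)$ by $q^{d(\theta)}=|H|_p/\theta(1)_p$. Integrals are taken with respect to the Euler characteristic $\chi_c$ of semialgebraic sets. It is additive, satisfies Fubini's theorem, equals $(-1)^n$ on an open $n$-cell, and vanishes on half-open intervals. All sets over which we integrate are finite unions of polyhedral cells.

Let $G$ and $C$ be normal subgroups of a finite group $A$ with $[G,C]=1$. For $GC\le E\le A$ consider the pairs consisting of a normalised factor set of $E/G$ and a map $C\to\CC^\times$. Let $\cH(E)$ be the abelian group of these, modulo the pairs $(\partial\xi,\xi|_C)$ for maps $\xi:E/G\to\CC^\times$ with $\xi(1)=1$.

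A \emph{family} is an $A/C$-set $\cX$ with an $A$-equivariant choice of characters $\theta_x\in\Irr(G_x)$. If $E$ stabilises the orbit $Gx$, then $E=GE_x$. A projective representation of $E_x$ associated with $\theta_x$ then defines $\alpha_x\in\cH(E)$, through its factor set and its scalar values on $C$. The \emph{class} $[\cX]$ is the collection of polynomials
\[[\cX]_E=\int_{(\cX/G)^E}\alpha_x\,t^{d(\theta_x)}\]
with coefficients in the group ring $\mathbb Z\cH(E)$; rational exponents are allowed. It is \emph{constant} if no positive power of $t$ occurs. The \emph{type} of $x$ consists of $d(\theta_x)$, the group $GA_x$ and $\alpha_x\in\cH(GA_x)$. By descending induction on $E$, knowing $[\cX]$ is the same as knowing $\chi_c$ of the set of orbits of each type.

For $C\le A'\le A$, a family $\cX'$ for $G\cap A'\lhd A'$ gives a family $A\times_{A'}\cX'$, whose class is written $\Ind[\cX']$. Replacing characters by Clifford correspondents does not change the class, since induction preserves defects, factor sets and scalars on $C$.
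\end{notation}

\begin{defi}
For an $A/C$-set $Y$ let $\langle Y\rangle$ be the class of the family of all $(y,\theta)$ with $\theta\in\Irr(G_y)$. It depends only on the numbers $\chi_c(Y^H)$, $H\le A$. Put $\cS(G)=\langle Y\rangle$ for the open cone $Y$ over the complex of non-trivial $p$-subgroups of $G$. A chain of length $j$ gives a $j$-cell, so this is Dade's alternating sum. It is unchanged if one uses only normal chains, or only chains of radical subgroups \cite{TW}. We say that $G$ has \emph{property} (D) if $\cS(G)$ is constant for all $A$ and $C$.
\end{defi}

\begin{lem}\label{transfer}
\textup{(a)} Suppose that $A$ induces $\Aut(G)$, that $C=\mathrm C_A(G)$ and that $\cS(G)$ is constant. Then $G$ has \textup{(D)}. If $G$ is perfect, so has every quotient by a central $p'$-subgroup $Z$ whose automorphisms lift to $G$.

\textup{(b)} Let $N=N_1\times\dots\times N_s\le G$ have index prime to $p$, and let $A$ permute the $N_i$. If every $N_i$ has \textup{(D)}, then $\cS(G)$ is constant.
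\end{lem}
\begin{proof}
(a) Constancy means that the orbits of pairs $(\sigma,\theta)$ of positive defect and opposite signs can be matched equivariantly with equal types. Equality of types survives shrinking $A$ or $C$. For $C=\mathrm C_A(G)$ it depends only on the image of $A$ in $\Aut(G)$, by the block-free part of the butterfly theorem \cite[Theorem 5.3]{Sp17}. For $G/Z$ use $A_Z/Z$, in which the centraliser of $G/Z$ is $C/Z$.

(b) The complex of $N$ is equivariantly homotopy equivalent to the join of those of the $N_i$ \cite[2.6]{Qu}. So we may use the product of the cones. An $E$-stable $N$-orbit of pairs then amounts to an $E_{N_i}$-stable $N_i$-orbit of pairs for one $i$ in each $E$-orbit of factors. Here we work modulo the other factors. Its element of $\cH(E)$ arises from theirs by tensor induction and multiplication, and its defect is a positive linear combination of theirs. Hence $\cS(N)$ is constant.

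Finally $G$ and $N$ have the same $p$-subgroups. By Clifford theory, the type of $(y,\theta)$ for $N$ determines the number and types of the pairs for $G$ above it, and they have the same defect as $\theta$.
\end{proof}

\begin{lem}\label{blocks}
Let $G$ be quasi-simple of Lie type in characteristic $p$, with $p\nmid|\mathrm Z(G)|$. If $G$ has \textup{(D)}, then it satisfies the Character Triple Conjecture for $p$.
\end{lem}
\begin{proof}
Take $C=\mathrm C_A(G)$. The conjecture says that an alternating sum of $A$-classes of block isomorphism classes vanishes. We may compute this sum with radical chains, for which $G_\sigma$ is parabolic. The blocks of positive defect of $G_\sigma$ have a Sylow $p$-subgroup $U$ of $G$ as defect group, and are determined by their characters on $\mathrm Z(G)$. For $G$ this is \cite{Hu}, and for proper parabolic subgroups it follows from $p$-constraint. Moreover $\mathrm C_A(U)=C\times\mathrm Z(U)$ by \cite[2.6.5]{GLS}.

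In view of \cite[Definition 3.6]{Sp17}, it remains to check the following for two pairs of the same type. If $G\le J\le GA_{\sigma,\theta}$, and $\psi,\psi'$ are corresponding characters of the stabilisers in $J$ of the two pairs, then their blocks induce to the same block of $J$.

Both induced blocks are defined and have a defect group containing $U$. So their central characters vanish on the $p$-regular classes outside $C$. On classes inside $C$ they agree, because equality of the scalars gives $\psi(c)/\psi(1)=\psi'(c)/\psi'(1)$ for $c\in C\cap J$. A block is determined by its central character on $p$-regular classes.
\end{proof}

\begin{notation}\label{red}
Let $\bG$ be a connected reductive $k$-group, $\g$ its Lie algebra over $k$, and $G_0=\OO^{p'}(\bG(k))$. Suppose that $G_0\lhd A$ and $G_0\le G$, with $p\nmid|G:G_0|$. Suppose that $A/C$ acts on $\bG$ by semilinear automorphisms, extending the action of $G_0$ and inducing conjugation on $G_0$.

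Let $\cY(\bG)$ be the set of real cocharacters, that is, the union of the spaces $Y(\mathbf S)\otimes\RR$ over the $k$-split tori $\mathbf S$. For $\la\in\cY(\bG)$ we write $\g(\la=r)$ for a weight space. The roots with $\la>0$ define a unipotent group $\mathbf U_\la$ with group of $k$-points $U_\la$. Define $U_{\la\ge2}$ and $U_{\la>2}$ similarly.

Let $Y$ be obtained from $\cY(\bG)$ by identifying each $\la$ with its $U_\la$-conjugates, and put $\cD(G)=\langle Y\rangle$. It is the class of the pairs $(\la,\theta)$ with $\theta\in\Irr(G_\la U_\la)$. Let $\cL(G)$ be the class of the subfamily where $U_\la\le\ker\theta$. It involves only characters of Levi subgroups.

The set $Y$ is the product of the space of central real cocharacters with the open cone over the Tits building. The radical $p$-subgroups of $G$ are the $U_\la$. Hence $\cD(G)=\cS(G)$ for semisimple $\bG$. In general $\cD(G)$ is an integral of the induced classes of the $\cS(G_z)$ over central $z$. So it is constant if Lemma \ref{transfer}(b) applies with $N=G_0$.
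\end{notation}

\begin{assumption}\label{ass}
One of the following holds.
\begin{enumerate}
\item[(i)] $\bG(k)=\GL_n^\eps(q)$ and $A=\bG(k)\rtimes D$, where $D$ is generated by the standard field and graph automorphisms. Here $\eps=-1$ denotes the unitary group. Let $\beta$ be the trace form on $\g$.
\item[(ii)] $p$ is odd, $\bG$ is a torus or is semisimple with $p$ very good, and $\g$ has a non-degenerate $\bG$-invariant symmetric form $\beta$ that $A$ preserves semilinearly.
\end{enumerate}
\end{assumption}

Let $e\in\g$ be nilpotent, with geometric orbit $\cO_e$. Let $h$ be the inverse of a $k$-cocharacter associated with $e$, so that $e\in\g(h=-2)$. The following facts are standard, see \cite[\S5]{Ja} and \cite{Mc}.
\begin{enumerate}
\item[(N1)] $\operatorname{ad}e:\g(h=m)\to\g(h=m-2)$ is onto for $m\le1$ and injective for $m\ge1$.
\item[(N2)] $\bG_e=\bJ\rtimes\bR$, where $\bJ=\bG_e\cap\mathbf U_{-h}$ is the unipotent radical, and $\bR=\bG_{e,h}$ is reductive with $p\nmid|\bR:\bR^\circ|$.
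\item[(N3)] $J=\bJ(k)$ permutes the possible $h$ simply transitively.
\end{enumerate}
Put $A'=A_{e,h}$ and $R_e=G\cap A'$. Then $A_e=J\rtimes A'$, and $(\bR^\circ,R_e,A',C)$ is again as in \ref{red}. The formula below determines $\cD(G)$, which is its term for $e=0$.

\begin{theorem}\label{rec}
Under Assumption \ref{ass},
\[\cL(G)=\sum_e t^{\frac12\dim\cO_e}\,\Ind\cD(R_e),\]
where $e$ runs over representatives of the $A$-orbits of nilpotent elements of $\g$.
\end{theorem}

Fix a non-trivial Galois-invariant character $\psi$ of $(k,+)$. The group $U_{\la\ge2}/U_{\la>2}$ is centralised by $U_\la$ and is $A_\la$-isomorphic to $\g(\la=2)$. Its characters are $\psi_{e,\la}:x\mapsto\psi(\beta(e,x))$ for $e\in\g(\la=-2)$. By (N1) the form $\beta(e,[x,y])$ on $\g(h=1)$ is non-degenerate. So there is a unique $\zeta_e\in\Irr(U_h)$ above $\psi_{e,h}$, and
\[d(\zeta_e)=\dim\mathbf U_h-\tfrac12\dim\g(h=1)=\tfrac12\dim\cO_e.\]

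\begin{lem}\label{weil}
The character $\zeta_e$ extends to a character $\hat\zeta_e$ of $U_h\rtimes A'/C$.
\end{lem}
\begin{proof}
We may assume $\g(h=1)\neq0$. Let $p$ be odd. The element $h(-1)$ acts on the extraspecial group $U_h/\ker\psi_{e,h}$ and inverts it modulo its centre. The action of $A'$ commutes with this involution, so it factors through the symplectic group. Now use the Weil representation \cite[Theorem 2.4]{Ge}.

Let $p=2$, so that we are in case (i). It suffices to find $A''\lhd A'$ with cyclic quotient, and an extension to $U_hA''/C$ whose restriction to $A''$ is $A'$-invariant and nowhere zero. Indeed such an extension is $A'$-invariant by Gallagher's theorem. Split the natural module as $V_0\oplus V_1$ by the parity of the weights of $h$. For $1+x\in U_h$ let $w:V_0\to V_1$ be the corresponding component of $x$ of weight one. These $w$ form a vector space $W$.

If $\eps=1$, let $A''$ consist of the semilinear maps in $A'$. The function $1+x\mapsto\psi(\tr ex)$ is an $A''$-invariant linear character of the subgroup $w=0$. Extend it trivially to $A''$ and induce. On $A''$ this gives the permutation character of $W$. It is $A'$-invariant, as $W$ and its dual have the same permutation character.

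If $\eps=-1$, let $A''=\bR(k)$ and put $c=\tr(ex|V_0)+\tr(ex|V_1)^q$. Multiplying two elements of $U_h$ adds the pairs $(w,c)$ and $(w',c')$, with the extra term $\tr(e[w',w^*])$ in the second place. So $U_h$ maps $A''$-equivariantly onto the Heisenberg group of this skew-hermitian form on $W$. By \cite[Theorem 3.3 and Corollary 4.9.2]{Ge} there is an extension with values $(-1)^{\dim W}(-q)^{\dim W^g}$ for $g\in A''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rec}]
We compute in two ways the class of the family $\cX$ of pairs $(\la,\theta)$ with $\theta\in\Irr(G_\la U_\la)$ trivial on $U_{\la>2}$. As $A$ is finite, an element stabilising a ray of cocharacters fixes it pointwise. So we may always integrate along rays first.

\emph{Step 1: scaling $\la$.} The group $G_\la U_\la$ is constant along the ray $c\la$, $c>0$. Let $\theta$ be non-trivial on $U_\la$. Then $\theta$ is trivial on $U_{c\la>2}$ for $c$ in an interval $(0,c_0]$, and trivial on $U_{c\la\ge2}$ for $c\in(0,c_0)$. The first interval has $\chi_c=0$, and the second has the same $\chi_c$ as the ray. Hence $[\cX]=\cL(G)$, and the subfamily where $\theta$ is trivial on $U_{\la\ge2}$ has class $\cD(G)$.

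\emph{Step 2: fixing $e$.} By the Clifford correspondence, the rest of $\cX$ may be replaced by the triples $(e,\la,\theta)$ with $0\ne e\in\g(\la=-2)$ and
\[\theta\in\Theta(\la):=\Irr(G_{e,\la}U_\la\mid\psi_{e,\la}).\]
Such an $e$ is nilpotent. Fix $e$ and $h$. The smallest split torus supporting $\la$ has $e$ as a weight vector, since its characters take distinct values on $\la$. So it lies in the stabiliser $\bJ\rtimes h(\mathbb G_m)\bR$ of the line through $e$. By conjugacy of maximal split tori, $\la$ is $J$-conjugate to $h+\nu$ with $\nu\in\cY(\bR^\circ)$. Reduction modulo $\bJ$ shows that $\nu$ is unique. Thus the orbit of $e$ contributes the integral of $\Theta(h+\nu)$ over $\nu$, with
\[A_{e,h+\nu}=J_{h+\nu}\rtimes A'_\nu.\]

\emph{Step 3: scaling $\nu$.} Let $\la=h+c\nu$ with $c\ge0$, and let $\la'=h+c'\nu$ with $c'$ slightly larger than $c$. Let $\mathbf Q$ be the unipotent group given by the roots with $\la=0$ and $\nu>0$, and put $Q=\mathbf Q(k)$. Then $U_{\la'}=Q\ltimes U_\la$ and $J_{\la'}=1$. The group $U_{\la'\ge2}$ is given by the roots with $\la>2$, or with $\la=2$ and $\nu\ge0$. Hence the characters of $U_{\la\ge2}$ above $\psi_{e,\la'}$ are the $\psi_{y,\la}$ with
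\[y\in e+\g(\la=-2,\ \nu>0).\]

The weights of $h$ on $\operatorname{Lie}\mathbf Q$ are $\le0$, and $\operatorname{ad}e$ preserves the weights of $\nu$. By (N1), the $\mathbf Q$-orbit of $e$ is therefore open in this affine space. It is also closed, since $\mathbf Q$ is unipotent. The stabiliser $\mathbf Q_e$ is contracted by $\nu$, so it is connected. By Lang's theorem $Q$ is transitive on the $\psi_{y,\la}$. The Clifford correspondence now identifies $\Theta(\la')$, with its types, with
\[\Irr\bigl((R_e)_\nu\,Q_e\,U_\la\mid\psi_{e,\la}\bigr).\]

If $c>0$, then $\mathbf Q$ is the centraliser of $\la$ in $\mathbf U_{-h}$. So $Q_e=J_\la$ by (N2), and the displayed set is $\Theta(\la)$. The integrand along the ray is thus a right-continuous step function of $c>0$. The intervals $[c_1,c_2)$ and $[c_1,\infty)$ contribute nothing, so we may replace the integrand by its value for small $c>0$.

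That value is given by the case $c=0$. Then $Q_e$ is the group $U'_\nu$ attached to $\nu$ in $\bR^\circ$. By Lemma \ref{weil}, the displayed set consists of the products $\hat\zeta_e\theta$ with $\theta\in\Irr((R_e)_\nu U'_\nu)$. This holds for $\nu=0$ as well. Multiplication by $\hat\zeta_e$ adds $\frac12\dim\cO_e$ to $d(\theta)$ and changes nothing else in the type. So the orbit of $e$ contributes $t^{\frac12\dim\cO_e}\Ind\cD(R_e)$.
\end{proof}

\section{Results for the individual series}
We now compute $\cL(G)$ and solve the recursion. For groups with connected centre we use a Jordan decomposition that commutes with automorphisms and with multiplication by linear characters, see \cite[Theorem 3.1]{CS13} and \cite[Theorem 7.1]{DM}. It preserves the $p$-parts of degrees. For unipotent degrees see \cite[\S13.8, \S13.9]{Ca}. We write $N$ for the number of positive roots, and $m_i$ for the multiplicity of $i$ in a partition $\mu$.

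\subsection{Linear and unitary groups}
Let $\w G=\bG(k)=\GL^\eps_n(q)$, $G=\SL_n^\eps(q)$, $A=\w G\rtimes D$ and $C=\mathrm Z(\w G)$. Write $F_p$ and $\gamma$ for the standard field and graph automorphisms. Call a point $x$ of a family \emph{split} if $GA_x=(GA_x\cap\w G)(GA_x\cap D)$ and $\theta_x$ extends to $(GD)_x$. Call the family split if every $A$-orbit contains a split point.

Let $\w\cX$ be the set of $\w G$-orbits of pairs $(x,\w\theta)$, where $\w\theta$ extends $\theta_x$ to $\w G_x$. The group $\Gamma=\Irr(\w G/G)\rtimes D$ acts on $\w\cX$, and each point has a defect and a central character on $C$.

\begin{lem}\label{split}
The class of a split family is determined by the Euler characteristics of the sets of $B$-fixed points in $\w\cX$ with given defect and central character, for $B\le\Gamma$.
\end{lem}
\begin{proof}
We follow \cite[\S2]{Sp12}. These numbers determine $\chi_c$ of the set of points with given stabiliser $B$, defect and central character. Represent such a point by $(x,\w\theta)$ with $x$ split. Then $GA_x\cap\w G$ is the common kernel of $B\cap\Irr(\w G/G)$, and $GA_x\cap D$ is the image of $B$ in $D$.

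Take a representation affording $\w\theta$, and a representation of $(GD)_x$ that agrees with it on $G_x$. Their product is a projective representation of $A_x$. Its scalars on $C$ are the central character. Its factor set is given by the linear characters $\xi$ with $\w\theta^a=\w\theta\xi$ for $a\in(GD)_x$, and $B$ records these. So the type of $x$ is determined.
\end{proof}

\begin{prop}\label{typeA}
The groups $\SL_n^\eps(q)$ have property \textup{(D)}.
\end{prop}
\begin{proof}
If $e$ has Jordan type $\mu$, then $\w R:=\bR(k)=\prod_i\GL^\eps_{m_i}(q)$. By induction on $n$, the class $\cD(R_e)$ is constant for $e\ne0$. For every $e$, its constant term is the class of the pairs $(z,\mathrm{St}\cdot\tau)$. Here $z\in\cY(\bR)$ is central, $\mathrm{St}$ is the restricted Steinberg character, and $\tau$ is a linear character of $R_e/\prod_i\SL_{m_i}^\eps(q)$. Let $\cX'$ be the union of the induced families, with $d$ raised by $\frac12\dim\cO_e$.

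It suffices to prove $[\cX']=\cL(G)$. For then Theorem \ref{rec} shows that $\cD(G)_E=\pm\cS(G)_E$ is constant, and Lemma \ref{transfer}(a) applies. For $n=2$ we apply it to $\GL_2(q)\rtimes\langle F_p\rangle$.

\emph{Step 1: the family defining $\cL(G)$ is split.} Take $\la$ dominant, so that $A_\la=\w L\rtimes D_\la$ for a standard Levi subgroup $\w L$. Let $L=G\cap\w L$, and let $L_0\le L$ be the product of the special linear and unitary factors. By \cite[Theorem 4.1]{CS17}, the characters of each factor have a transversal under diagonal automorphisms that is stable under field and graph automorphisms, and its members extend to their stabilisers under the latter. Taking products and tensor induction, we get a $D_\la$-stable $\w L$-transversal in $\Irr(L_0)$ whose members $\theta_0$ extend to $L_0D_{\la,\theta_0}$. They also extend to $\w L_{\theta_0}$.

Let $\theta\in\Irr(L\mid\theta_0)$. Its Clifford correspondent $\theta_1$ extends $\theta_0$ and is $\w L_{\theta_0}$-invariant. Suppose that $ga$ fixes $\theta$, with $g\in\w L$ and $a\in D_\la$. After adjusting $g$ by $L$, it fixes $\theta_0$. Then $g$ and $a$ each fix $\theta_0$, hence also $\theta_1$ and $\theta$. Finally, since $\theta_1$ is $D_{\la,\theta}$-invariant, it combines with an extension of $\theta_0$ to $L_0D_{\la,\theta}$ to give a character of $L_{\theta_0}D_{\la,\theta}$. Inducing this extends $\theta$.

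\emph{Step 2: $\cX'$ is split.} Let $e_0$ be in Jordan form, with $h_0$ diagonal. The map $\gamma$ reverses the order of the blocks. The permutation matrix restoring the order has determinant $1$ unless some block has odd size, and then we may change the sign on that block. So $w\gamma$ fixes $(e_0,h_0)$ for some $w\in\SL_n(p)$.

For $\eps=1$ put $e=e_0$ and $D'=\langle F_p,w\gamma\rangle$. For $\eps=-1$ use Lang's theorem in $\SL_n$ to conjugate $w\gamma F_q$ to $\gamma F_q$. This takes $(e_0,h_0)$ to a rational pair $(e,h)$. It takes $F_p$ to $gF_p$ with $g\in G$, and we put $D'=\langle gF_p\rangle$. In both cases $A'=\w RD'$, where $D'\le GD$ is abelian.

Now $\w R$ fixes $(z,\tau)$, so the stabiliser factorises. The Steinberg character extends to $A'$, through the homology of the building. The linear character $\tau$ extends to $R_eD'_\tau$ because $D'$ is abelian.

\emph{Step 3: labels.} Let $M=\bar k^\times\times\RR$, written multiplicatively, with $F(s,r)=(s^{\eps q},\eps r)$. The pairs $(\la,\w\theta)$ with $\w\theta\in\Irr(\w G_\la)$ correspond, up to conjugacy, to $F$-invariant partition-valued functions on $M$ of total size $n$. Record where the columns of length $b$ lie. This gives $F$-stable multisets $X_b$ in $M$, of sizes $a_b$ with $\sum ba_b=n$. If $\mu$ is the partition with $a_b$ columns of length $b$, then $d=N-\sum a_b\binom b2=\frac12\dim\cO_\mu$.

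The group $\Gamma$ acts through $M$: linear characters act by translation, $F_p$ by the $p$-th power on $\bar k^\times$, and $\gamma$ by inversion. Put $c_b=\prod X_b\in M^F$. The central character is the first coordinate of $\prod_bc_b^b$.

\emph{Step 4: we may replace each non-empty $X_b$ by $c_b$.} Write $X_b=\{(s_l,r_l)\}$ with $r_1\ge\dots\ge r_a$. Let $x_j$ be the sum of $\prod_{l\in I}s_l$ over the $j$-subsets $I$ maximising $\sum_{l\in I}r_l$, and put $\rho_j=r_j-r_{j+1}$. For given $c_b$, the pairs $(x_j,\rho_j)$, $0<j<a$, are coordinates for $X_b$. Their only constraints are that $\rho_j\ge0$, and that $\rho_j=0$ when $x_j=0$.

Both $F$ and $\Gamma$ act on the $x_j$ independently of the $\rho_j$, and they preserve or reverse the order of the $\rho_j$. Fix the $x_j$. If one of them is non-zero, the invariant $(\rho_j)$ form a closed orthant of positive dimension, which has $\chi_c=0$. So over each $B$-fixed $c_b$, the $B$-fixed fibre has $\chi_c=1$.

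\emph{Step 5: comparison.} The part of $\w{\cX'}$ belonging to $\mu$ has one coordinate $c'_i\in M^F$ for each $i$ with $m_i>0$. A linear character $\xi$ multiplies $c_i'$ by $\xi^i$, and the central character is given by $\prod_i(c_i')^{m_i}$. Put $c'_i=\prod_{b\ge\mu'_i}c_b$, where $\mu'$ is the conjugate partition. This triangular substitution is a $D$-equivariant bijection. It respects linear characters because $\sum_{b\ge\mu_i'}a_b=i$. It respects central characters because $\sum_{\mu'_i\le b}m_i=b$ when $a_b>0$. Now apply Lemma \ref{split}.
\end{proof}

\subsection{Generating functions}
Put $x_b=z^{\lceil b/2\rceil}t^{-\lfloor b^2/4\rfloor}$ for $b\ge-1$, and $y_b=x_bx_{b-1}=z^bt^{-\binom b2}$. Let $\Pi_c=\prod_{b=1}^c(1-y_b)$ and $\Pi=\Pi_\infty$.

A \emph{shape} $\Lambda$ is the multiset $l_1\ge\dots\ge l_c\ge0$ of entries of a Lusztig symbol, up to the usual shift. No entry occurs three times. Let $s(\Lambda)$ be the number of unrepeated entries, so that there are $2^{s(\Lambda)}$ ordered symbols of shape $\Lambda$. With $\pi_i=l_i-\lfloor(c-i)/2\rfloor$ and $\pi_{c+1}=0$, put $y^\Lambda=\prod_by_b^{\pi_b-\pi_{b+1}}$. By the degree formula $y^\Lambda=z^nt^{-a}$, where $n$ is the rank and, for odd $q$, $q^a$ is the $p$-part of the degree. For $j=0,1$ put
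\[\Phi_j(u)=\sum_{s(\Lambda)\equiv j\ (2)}u^{s(\Lambda)}y^\Lambda.\]

Given a sequence $\mathbf n=(1,n_1,n_2,\dots)$, consider the sum
\begin{equation}\label{sigma}
\sum_\mu z^{\lfloor|\mu|/2\rfloor}\,t^{\frac12\dim\cO_\mu-N}\prod_in_{m_i}.
\end{equation}
Call it $\Sigma_{\rm sp}$ when $\mu$ runs over the symplectic partitions and $i$ is even. Call it $\Sigma_j$ when $\mu$ runs over the orthogonal partitions with $|\mu|\equiv j$ modulo $2$ and $i$ is odd.

\begin{lem}\label{gf}
\textup{(a)} Let $n_1=uv$ and $n_2=u^2+v^2-1$. For $m\ge3$ let $n_m=2uv$ if $m$ is odd and $n_m=u^2+v^2$ if $m$ is even. Then $\Sigma_j=\Pi\,\Phi_j(u)\Phi_j(v)$. If $u=2$ and $v\in\{0,2\}$, then also $\Sigma_{\rm sp}=\frac12\Pi\,\Phi_1(2)\Phi_0(v)$.

\textup{(b)} If $\mathbf n=(1,2,1,0,0,\dots)$, then $\Sigma_j=\prod_b(1+y_b)\sum_{s(\Lambda)\equiv j}2^{s(\Lambda)}(y^\Lambda)^2$.

\textup{(c)} If $\mathbf n=(1,0,-r,0,0,\dots)$, then $\Sigma_1=0$ and $\Sigma_0=\prod_{b\text{ odd}}(1-ry_b)\big/\prod_{b\text{ even}}(1-y_b)$.
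\end{lem}
\begin{proof}
Write the sum of $u^{s(\Lambda)}y^\Lambda$ over the multisets with $c$ entries as $f_c(u)/\Pi_c$. Summing over the differences $l_b-l_{b+1}$ gives
\[f_c(u)=y_{c-1}y_{c-3}\cdots\sum_Iu^{c-2|I|}\prod_{b\in I}(y_b^{-1}-1).\]
Here $I=\{b\mid l_b=l_{b+1}\}$ runs over the subsets of $\{1,\dots,c-1\}$ without consecutive elements. Hence $f_{-1}=0$, $f_0=1$ and
\begin{equation}\label{f}
f_{c+1}=ux_cf_c+(1-y_c)f_{c-1},\qquad \Pi\,\Phi_j=\lim_{c\equiv j}f_c.
\end{equation}

Let $\mu$ have columns $c_1\ge c_2\ge\cdots$. The centraliser dimension is $\frac12\sum c_i^2\pm\frac12(c_1-c_2+\cdots)$, with sign $+$ in the symplectic case. So the monomial in \eqref{sigma} is $x_{c_1}x_{c_2-1}x_{c_3}x_{c_4-1}\cdots$ for symplectic $\mu$, and $x_{c_1-1}x_{c_2}x_{c_3-1}\cdots$ for orthogonal $\mu$.

Let $S_c$ be the part of $\Sigma_{\rm sp}$ with $c_1=c$. Let $T_c$ be the part of $\Sigma_j$, $j\equiv c$, with $c_1\le c$. Removing the first column exchanges the two kinds of partitions and gives
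\begin{equation}\label{T}
S_c=x_cT_c,\qquad T_c=T_{c-2}+x_{c-1}\sum_{m=0}^cn_mS_{c-m}\quad(c\ge1).
\end{equation}
With $T_{-1}=0$ and $S_0=T_0=1$, these equations determine all $T_c$.

For (a), try $T_c=f_c(u)f_c(v)/\Pi_c$. Put $g_c=f_{c+1}(u)f_c(v)/\Pi_c$, and define $g'_c$ by exchanging $u$ and $v$. By \eqref{f},
\begin{gather*}
g_c=uS_c+g'_{c-1}=uS_c+vS_{c-1}+uS_{c-2}+\cdots,\\
(1-y_c)T_c=x_{c-1}\bigl(uvS_{c-1}+ug_{c-2}+vg'_{c-2}\bigr)+(1-y_{c-1})T_{c-2}.
\end{gather*}
The second line is \eqref{T}. Taking the limit of $T_c$, and of $g_c$ for even $c$, proves (a).

In (b), equation \eqref{T} says that $\Pi_cT_c$ satisfies \eqref{f} with $u=2$ and every $x_b$ squared. In (c) it reads $(1-y_c)T_c=(1-ry_{c-1})T_{c-2}$.
\end{proof}

\subsection{Symplectic and orthogonal groups}
Let $q$ be odd and let $\eta$ be the quadratic character of $k^\times$. We consider non-degenerate $k$-spaces $V$ of three \emph{kinds}: symplectic, odd orthogonal and even orthogonal. Let $G=I(V)$ be the isometry group, $\bG$ the connected group $\Sp(V)$ or $\SO(V)$, $A$ the group of semilinear similitudes, and $C=k^\times$.

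Then $A/G\le k^\times\rtimes\Gal(k/\mathbb F_p)$. We regard $E$ as given by a subgroup $\bar E=E/GC$ of $\langle\delta\rangle\times\Gal(k/\mathbb F_p)$, where $\delta$ rescales the form by a non-square. The group $\cH(E)$ does not depend on $V$. If $\bar E$ moves the isometry class of $V$, then $V$ contributes $0$ at $E$.

Nilpotent $G$-orbits correspond to decompositions $V=\bigoplus_iM_i\otimes k^i$, with spaces $M_i$ of dimension $m_i$ taken up to isometry \cite[IV.2]{SS}. Here $k^i$ carries a Jordan block and a form, both defined over $\mathbb F_p$. The form is alternating for even $i$, and symmetric of square determinant for odd $i$. Then $R_e=\prod_iI(M_i)$, and $A'$ consists of the tuples of semilinear similitudes with a common multiplier and field automorphism. Thus Theorem \ref{rec} gives, for each kind,
\begin{equation}\label{cl}
\sum_Vz^{\lfloor\dim V/2\rfloor}t^{-N}\cL(I(V))_E=\sum_\mu z^{\lfloor|\mu|/2\rfloor}t^{\frac12\dim\cO_\mu-N}\prod_i\ \sum_{\dim M_i=m_i}\cD(I(M_i))_E.
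\end{equation}
These equations determine the inner sums, by induction on the dimension. So we have the following criterion.

\begin{itemize}
\item[$(*)$] If the three left-hand sides are $\Sigma_{\rm sp},\Sigma_1,\Sigma_0$ for some $\mathbf n$, then the inner sums are $1$ for symplectic spaces and $n_m$ for orthogonal spaces of dimension $m$.
\end{itemize}

Let $X=(X_b)_{b\ge1}$ be a sequence of finite multisets in $\bar k\setminus\{\pm2\}$, defined over $k$ and almost all empty. Put $\Delta(X)=\prod_b\prod_{\tau\in X_b}(2+\tau)^b$. Let $\Lambda_\pm$ be shapes and $s_\pm=s(\Lambda_\pm)$. We require $(s_+,s_-)\equiv(1,0),(1,1),(0,0)$ modulo $2$ for the three kinds respectively. Write $\omega(\chi)=\chi(-1)/\chi(1)$.

\begin{lem}\label{packets}
The irreducible characters of the groups $I(V)$ of one kind fall into packets indexed by the triples $(X,\Lambda_+,\Lambda_-)$, with the following properties.
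\begin{enumerate}
\item[(a)] A packet has $2^{s_++s_-}$ members, or half as many in the symplectic case. For each member $\chi$ we have $z^{\lfloor\dim V/2\rfloor}t^{d(\chi)-N}=y^{\Lambda_+}y^{\Lambda_-}\prod_by_b^{|X_b|}$.
\item[(b)] If $s_-=0$, then $\omega(\chi)=\eta(\Delta(X))$. Otherwise $\omega$ sums to zero on the packet.
\item[(c)] $\delta$ stabilises each packet. It fixes all members if $s_-=0$, and none otherwise.
\item[(d)] Let $\sigma$ generate $\Gal(k/k_0)$. It permutes the packets and stabilises those with $X$ defined over $k_0$. It fixes all members of these.
\item[(e)] Let $s_-=0$, let $X$ be defined over $k_0$ with $[k:k_0]$ even, and let $\bar E=\langle\delta,\sigma\rangle$. Then $\chi$ extends to $E/C$ if and only if $\Delta(X)$ is a square in $k_0$.
\end{enumerate}
\end{lem}
\begin{proof}
A character of $\bG(k)$ has a semisimple label $s$ acting on the natural module $V^*$ of the dual group. It has an unordered symbol for each eigenspace $V^*_{\pm1}$, and a partition for each other pair of eigenvalues $x^{\pm1}$. Let $\Lambda_\pm$ be the shapes of the symbols, and put $x+x^{-1}$ into $X_b$ once for each column of length $b$. Characters of $I(V)$ inherit these labels.

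For the first two kinds, (a) is the Jordan decomposition. Note that each odd dimension has two spaces, with $\OO(V)=\SO(V)\times\{\pm1\}$. In the even orthogonal case, given $X$ and two unordered symbols, there are $1$, $2$ or $4$ characters of $\OO(V)$ according as $0$, $1$ or $2$ of the symbols are non-degenerate \cite[Proposition 1.7]{AMR}. This gives (a). For odd orthogonal spaces (b) and (c) are clear, so we exclude these spaces in the next three paragraphs.

The sign $\omega(\chi)$ is the spinor norm of $s$, which is $\eta(\Delta(X))\eta(\det V^*_{-1})$ by Zassenhaus' formula. If $s_-=0$, then $V^*_{-1}$ is split of dimension divisible by $4$. If $s_->0$, its two discriminants occur for equally many symbols. This proves (b).

Let $\w\chi$ be a character of the connected conformal group with the given labels. Its semisimple label $\w s$ lies in the special Clifford group of $V^*$. Let $\hat\eta$ be $\eta$ composed with the multiplier. Multiplication by $\hat\eta$ changes $\w s$ to $-\w s$. An element $g$ of the Clifford group centralising $s$ conjugates $\w s$ to $\det(g|V^*_{-1})\,\w s$. A reflection fixes a unipotent character of an even special orthogonal group exactly when its symbol is non-degenerate. So in the symplectic case $\hat\eta$ fixes $\w\chi$ if and only if $s_->0$. This is (c).

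In the even orthogonal case let $\gamma$ be a reflection. The same facts show that $\gamma$ fixes $\w\chi$ if and only if $s_+>0$, that $\gamma\hat\eta$ does so if and only if $s_->0$, and that $\hat\eta$ does so if and only if both hold. Now $\delta$ fixes $\chi$ exactly when $\hat\eta$ moves the characters of the full conformal group above $\chi$. This gives (c) when $s_+s_-=0$. If $s_+s_->0$, then $\w\chi$ has two constituents on $\SO(V)$, exchanged by $\delta$. As four characters of $\OO(V)$ lie above them, these four are permuted regularly by $\delta$ and multiplication by $\det$.

The first assertion of (d) follows from equivariance. Put $q_0=|k_0|$, and count by rank the members of $\sigma$-stable packets. The generating function is $\prod_b(1-z^b)^2/(1-q_0z^b)$ times a series independent of $\sigma$. The same is true of the $\sigma$-stable conjugacy classes. Indeed a class is given by partitions at the pairs of eigenvalues other than $\pm1$, and by dimensions and discriminants at $\pm1$ \cite[IV.2]{SS}, and $\sigma$ fixes the latter. Taking $\sigma=1$ shows that the two series agree. Brauer's permutation lemma now gives (d).

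In (e) we have $\omega(\chi)=1$. So $\chi$ has two extensions to the projective conformal group, and we must decide whether $\sigma$ fixes them. Their labels are $\pm\w s\in\mathrm{Spin}(V^*)$, with the same unipotent character. The two characters belonging to a degenerate symbol correspond to the two families of maximal isotropic subspaces of $V^*_{-1}$, and hence to the two lifts of $-1$ to $\mathrm{Spin}(V^*_{-1})$. Let $\w s_1$ be the lift so chosen, with $\w s_1=1$ if $V_{-1}^*=0$. The trace of $\w s\w s_1^{-1}$ on the spin module is invariant under Clifford conjugation of the label. It is a power of $2$ times a square root of $\Delta(X)\ne0$. So it distinguishes the two extensions, and $\sigma$ fixes them if and only if it lies in $k_0$.
\end{proof}

\begin{prop}\label{typeC}
For odd $q$ the groups $\Sp_{2n}(q)$ have property \textup{(D)}.
\end{prop}
\begin{proof}
Fix $\bar E$, and let $k_0$ be the fixed field of its image in the Galois group. By Lemma \ref{packets}, the $E$-invariant characters are those with $X$ defined over $k_0$, subject to $s_-=0$ if $\bar E\not\le\Gal(k/\mathbb F_p)$.

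Their elements $\alpha\in\cH(E)$ lie in a subgroup of order at most $2$. Suppose first that $\bar E$ is cyclic. Then an invariant character with $\omega=1$ extends to $E/C$. Applying this also to outer products shows that $\alpha$ may be identified with $\omega$. If $\bar E$ is not cyclic, we are in case (e). Then $\alpha$ comes from $H^2(\bar E,\CC^\times)$, which has order $2$, and is given by the quadratic character of $\Delta(X)\in k_0$.

The Levi subgroups are $G_\la=I(V_0)\times\prod_{r>0}\GL(V_r)$, where the $V_r$ are the weight spaces of $\la$. The invariant characters of $\GL(V_r)$ are labelled by multisets $X_b$ in $\bar k^\times$ defined over $k_0$. The same description of $\alpha$ holds, with $\Delta=\prod_b\prod_{x\in X_b}x^b$. Indeed $\Delta$ labels the central character. For non-cyclic $\bar E$, an extension to $E/C$ exists exactly when this character has a $\sigma$-invariant square root.

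Apply a character of the group of order at most $2$ to \eqref{cl}. By Lemma \ref{packets}(a) and (b), a packet then counts as $2^{s_+}v^{s_-}\xi(\Delta(X))$, halved in the symplectic case. Here $v\in\{0,2\}$ and $\xi$ is a character of $k_0^\times$ with $\xi^2=1$; neither depends on the kind.

The possible sets of $j$ positive weights form an open $j$-cell. So the general linear factors contribute $\sum_j(1-g)^j=1/g$, where $g$ is the generating function for a single factor. The sums over $X$ factorise over $b$, and are sums over monic polynomials. With $y=y_b$, the factor for $b$ is
\begin{equation}\label{factor}
\frac{(1-y)^2}{1-q_0y}\Big/\frac{1-y}{1-q_0y}\quad\text{if }\xi^b=1,\qquad\qquad (1-y)/1\quad\text{if }\xi^b\ne1.
\end{equation}
Both equal $1-y$. So the left-hand sides of \eqref{cl} are $\frac12\Pi\,\Phi_1(2)\Phi_0(v)$ and $\Pi\,\Phi_j(2)\Phi_j(v)$. By Lemma \ref{gf}(a) and $(*)$ we get $\cD(\Sp(V))_E=1$. Now apply Lemma \ref{transfer}(a).
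\end{proof}

\begin{prop}\label{typeO}
Let $q$ be odd and $V$ orthogonal of dimension at least $5$. Then $\cS(\Omega(V))$ is constant for $A=\Omega(V)$ and $C=\mathrm Z(\Omega(V))$.
\end{prop}
\begin{proof}
\emph{Step 1: weights.} Let $\vartheta$ be the spinor character, with value $\eta((v,v))$ on the reflection in $v$. Put $K=\{1,\det,\vartheta,\vartheta\det\}$. Let $-1\in H\le\OO(V)$, $\theta\in\Irr(H)$ and $x,y\in K$. Put $c_\theta(x,y)=0$ unless $\theta x=\theta y=\theta$. In that case let $c_\theta(x,y)=\pm1$ be the commutator of two matrices intertwining a representation affording $\theta$ with its twists by $x$ and $y$. It depends only on $\theta$ and $K'=\langle x,y\rangle$.

Sum $\frac14c_\theta(x,y)$ over all $x,y$ and over a $K$-orbit of characters. By Clifford theory, the result is $|\OO(V):H\Omega(V)|$ times the number of characters of $H\cap\Omega(V)$ below the orbit. For a stabiliser $H$, this index counts the $\Omega(V)$-orbits in the $\OO(V)$-orbit. So it suffices to show that $\cD(\OO(V))$, with $A=\OO(V)$ and $C=1$, is constant when $\theta$ is weighted by $c_\theta(x,y)\varphi(\theta)$, for $\varphi\in\{1,\omega\}$.

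We also allow $\varphi=w$, where $w=\vartheta(-1)=\eta(\det V)$. Then we may sum over the two spaces of each dimension. Indeed $w$ separates them, and if $w=-1$ then twisting by $\vartheta$ kills the sum for $\varphi=\omega$. Rescaling the form exchanges $\vartheta$ and $\vartheta\det$, so we omit $K'=\langle\vartheta\det\rangle$. If $\vartheta\in K'$, only spaces with $w=1$ contribute, so we omit $\varphi=w$ there.

The correspondences in the proof of Theorem \ref{rec} are given by induction and by tensoring with $\hat\zeta_e$, so they preserve the weights. The weights are multiplicative on $\prod_iI(M_i)$. For $M_i\otimes k^i\cong M_i^{\perp i}$ when $i$ is odd, and the symplectic factors lie in $\Omega(V)$. Hence \eqref{cl} holds with weights for the orthogonal kinds, and the symplectic factors contribute $1$ by the proof of Proposition \ref{typeC}. It remains to identify the left-hand sides with series from Lemma \ref{gf}. For $K'=1$ and $\varphi\in\{1,\omega\}$ this was done in that proof.

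\emph{Step 2: twisting.} As seen in the proof of Lemma \ref{packets}, $\det$ fixes $\chi$ if and only if $s_+=s_-=0$. Twisting by $\vartheta$ replaces $s$ by $-s$. So it can fix $\chi$ only if $X=-X$ and the two unordered symbols agree. Assume this. If the symbol is degenerate there is one character, and it is fixed. Otherwise exactly two of the four characters are fixed. In odd dimension they are those on the space with $w=1$. In even dimension $\vartheta^\delta=\vartheta\det$, so $\vartheta$, $\det$ and $\delta$ generate a dihedral group of order $8$. As $\langle\det,\delta\rangle$ acts regularly, the point stabilisers are the conjugate groups $\langle\vartheta\rangle$ and $\langle\vartheta\det\rangle$.

Suppose that $K$ fixes $\chi$, and $\dim V=2n$. Then $c_\chi(\det,\vartheta)=1$ if and only if $\vartheta$ fixes the two constituents of $\chi$ on $\SO(V)$. The twisted label is taken back to the original one by an orthogonal involution anticommuting with $s$. Its two eigenspaces are exchanged by $s$, so its determinant is $(-1)^n$. Hence $c_\chi(\det,\vartheta)=(-1)^n$.

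A multiset $X_b=-X_b$ consists of pairs $\pm\tau$ and at most one further element $0$. For a general linear factor it consists of pairs $\pm x$. The parameters $4-\tau^2$ and $-x^2$ both run over $\bar k^\times$, and they enter $\Delta$ in the same way. So for $\vartheta\in K'$ the pairs cancel in the quotient corresponding to \eqref{factor}, which becomes $1\pm y_b$. For $K'=\langle\vartheta\rangle$ and $\varphi=1$ the sign is $+$, and we obtain the series of Lemma \ref{gf}(b).

\emph{Step 3: the other cases.} Here only packets with $s_+=s_-=0$ contribute. If $\det\in K'$, this is Step 2. For $(K',\varphi)=(1,w)$ and $(\langle\vartheta\rangle,\omega)$, the other packets contain both signs equally often. In even dimension this is because a non-degenerate shape occurs equally often with both discriminants. In odd dimension use $\delta$ and $\det$ respectively.

We have $\Phi_0(0)=\prod_{b\text{ even}}(1-y_b)^{-1}$. So the shapes $\Lambda_\pm$ can be absorbed by allowing $\pm2\in X_b$ for even $b$. For even $b$ all signs are trivial, and the factor is
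\[\frac1{1-qy}\Big/\frac{1-y}{1-qy}\quad\text{if }\vartheta\notin K',\qquad\qquad\frac{1+y}{1-qy^2}\Big/\frac{1-y^2}{1-qy^2}\quad\text{if }\vartheta\in K'.\]
Both equal $1/(1-y)$.

For odd $b$ the factor is $1-ry$ with $r$ independent of $b$. This follows from \eqref{factor} and Step 2, except when $\varphi=w$. In that case $X_b$ has weight $\eta(\prod(4-\tau^2))$. The sum over $X_b$ is a Dirichlet $L$-function with conductor of degree $2$, so it is linear in $y$ and equals $1-\eta(-1)y$. The general linear series is $(1-\eta(-1)y)/(1-\eta(-1)qy)$. Thus $r=\eta(-1)q$. In every case we obtain the series of Lemma \ref{gf}(c).
\end{proof}

\begin{prop}\label{exc}
For $p\ge5$ the groups $\mathsf G_2(q)$ and $\mathsf F_4(q)$ have property \textup{(D)}.
\end{prop}
\begin{proof}
Take $A=G\rtimes\Gal(k/\mathbb F_p)$, $C=1$ and $E=G\rtimes\Gal(k/k_0)$. Then $\cH(E)=1$. Let $F_0$ be the Frobenius map over $k_0$, and put $T=t^{-1}$. Let $\mathbf T^*$ be a split maximal torus of the dual group, $W$ its Weyl group and $\mathfrak a=X(\mathbf T^*)\otimes\RR$.

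For $(s,\la)\in\mathbf T^*\times\mathfrak a$ let $\Psi$ be the system of roots trivial on $s$ and orthogonal to $\la$. The stabiliser of $(s,\la)$ in $W$ is $W(\Psi)$. No component of $\Psi$ has type $\mathsf D_4$. So the labels $\rho$ of unipotent characters of type $\Psi$, and the $p$-parts $q^{a(\rho)}$ of their degrees, are unaffected by twisting a component. By the Jordan decomposition, $T^N\cL(G)_E$ is the integral of $T^{a(\rho)}$ over the $F_0$-stable $W$-orbits of triples $(s,\la,\rho)$.

Define polynomials $\kappa$, multiplicative over components, by $\sum_\rho T^{a(\rho)}=\sum_{\Psi'}\kappa(\Psi')$. Here $\Psi'$ runs over the $W(\Psi)$-classes of parabolic subsystems of $\Psi$. The tables of degrees give
\begin{gather*}
\kappa(\mathsf A_n)=T^{n(n+1)/2},\quad\kappa(\mathsf B_2)=2T+T^4,\quad\kappa(\mathsf B_3)=\kappa(\mathsf C_3)=3T^4+T^9,\\
\kappa(\mathsf B_4)=3T^6+3T^9+T^{16},\quad\kappa(\mathsf G_2)=6T+T^6,\quad\kappa(\mathsf F_4)=12T^4+T^{10}+4T^{13}+T^{24}.
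\end{gather*}
For each irreducible type choose a bijection realising the defining identity. At most one component of any $\Psi'$ is not of type $\mathsf A$, so automorphisms of $\Psi'$ act trivially on the set counted by $\kappa(\Psi')$.

Hence each $W$-class of pseudo-Levi subsystems $\Psi'$ contributes $\kappa(\Psi')$ times $\chi_c$ of the $F_0$-fixed points of $(Z'\times\mathfrak a')/W'$. Here $\mathfrak a'=\Psi'^\perp$ and $W'=W_{\Psi'}$. The set $Z'$ is the union of the components of $\bigcap_{\alpha\in\Psi'}\ker\alpha$ on which no further root is identically trivial.

This Euler characteristic is $1$. If $\mathfrak a'=0$, then $Z'$ is a single orbit $\{s^{\pm1}\}$. Otherwise the marks of the extended diagram show that $Z'$ is connected, and the Euler characteristic is
\[\frac1{|W'|}\sum_{w\in W'}|Z'^{wF_0}|\,(-1)^{\dim\mathfrak a'^w}=\frac1{|W'|}\sum_{w\in W'}\det(1-q_0w\mid\mathfrak a').\]
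By inspection, the roots in $\mathfrak a'$ span a subspace of codimension at most one. As $W'$ contains their reflections and $-1$, it has no invariants in $\bigwedge^i\mathfrak a'$ for $i>0$. So the sum is $1$.

The pseudo-Levi subsystems that are not parabolic are $\mathsf A_1\w{\mathsf A}_1$ and $\mathsf A_2$ in $\mathsf G_2$. In $\mathsf F_4$ they are $\mathsf A_1^2$, $\mathsf A_1^2\w{\mathsf A}_1$, $\mathsf A_3$, $\mathsf A_1\mathsf B_2$, $\mathsf A_1\mathsf C_3$, $\mathsf A_2\w{\mathsf A}_2$, $\mathsf A_3\w{\mathsf A}_1$ and $\mathsf B_4$. Summing over these and the parabolic ones, $T^N\cL(G)_E$ equals $1+8T+T^2+T^3+T^6$ for $\mathsf G_2$, and for $\mathsf F_4$ it equals
\[1+4T+4T^2+3T^3+21T^4+4T^5+5T^6+T^7+5T^9+2T^{10}+4T^{13}+T^{16}+T^{24}.\]

The groups $\bR$ are as follows, with $a=N-\frac12\dim\cO_e$; see \cite[\S13.1]{Ca}, \cite{Al} and \cite{LT}. For $\mathsf G_2$ they are $1,S_3,\SL_2,\SL_2,\mathsf G_2$, with $a=0,1,2,3,6$. For $\mathsf F_4$ they are
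\[\begin{array}{c|cccccccc}
a&0&1&2&3&3&4&5&6\\
\bR&1&S_2&S_2&\SL_2&\SO_3&S_4&\SL_2\times S_2&\SL_2\\\hline
a&6&7&9&9&10&13&16&24\\
\bR&\SL_2^2.2&\SL_2&\mathsf G_2&\SL_3.2&\SL_2\times\SO_3&\SL_4.2&\Sp_6&\mathsf F_4
\end{array}\]
The characters of defect zero of $R_e$ correspond to $\Irr(R_e/\OO^{p'}(R_e))$, through an extension of the Steinberg character. Sum their number over the rational orbits in $\cO_e$. The result is $2$ when $\SO_3$ occurs. Otherwise it is $1,4,8,21$ for the component groups $1,S_2,S_3,S_4$. All these pairs are $E$-invariant, since $\cO_e$ has a point over $\mathbb F_p$ for which Frobenius acts trivially on the component group.

So the constant terms of the $\cD(R_e)$ already give the two polynomials above. Treat $\mathsf G_2$ first. For $e\ne0$ the class $\cD(R_e)$ is constant, by Lemma \ref{transfer} and Propositions \ref{typeA} and \ref{typeC}. By Theorem \ref{rec}, $\cD(G)$ is constant too, and Lemma \ref{transfer}(a) applies.
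\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
The groups listed in Theorem \ref{main} have (D), by Propositions \ref{typeA}, \ref{typeC} and \ref{exc}. So do their quasi-simple quotients, by Lemma \ref{transfer}(a). Lemma \ref{blocks} gives the Character Triple Conjecture. If the Schur multiplier is not exceptional, these quotients are all the covering groups of the simple group.

As recalled in the proof of Lemma \ref{blocks}, the blocks of positive defect are separated by the characters of the centre. So Proposition \ref{typeO} is Dade's ordinary conjecture for $\Omega(V)$. Its case of the trivial central character is the conjecture for the simple quotient. The other simple classical groups are covered by Theorem \ref{main}.
\end{proof}

\end{document}
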